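\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[DIV=12]{typearea}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Uniqueness of self-similar profiles in Smoluchowski's coagulation equation for the free-molecular kernel and other generalised convex kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

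\begin{document}
\maketitle

\begin{abstract}
We prove that the self-similar profiles of Smoluchowski's coagulation equation are unique up to scaling for a class of homogeneous kernels described by two linear differential inequalities. No smallness condition is needed, and the result covers both the profile with finite mass and the profiles with fat tails. The class contains the free-molecular and the Brownian kernel of aerosol physics, the kernels $x^\alpha y^\beta+x^\beta y^\alpha$ with $-1<\alpha\le 0\le\beta<1$, and $(x+y)^\lambda$ with $0<\lambda<1$. The proof rests on a comparison principle for a weighted second primitive of the profile. This principle also gives explicit stability bounds under rough perturbations of the kernel.
\end{abstract}

\section{Introduction}

We study the self-similar solutions of Smoluchowski's coagulation equation
\begin{equation}\label{eq:Smol}
\partial_t\phi(\xi,t)=\frac12\int_0^\xi K(\xi-\eta,\eta)\phi(\xi-\eta,t)\phi(\eta,t)\dd\eta-\phi(\xi,t)\int_0^\infty K(\xi,\eta)\phi(\eta,t)\dd\eta .
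\end{equation}
Here $\phi(\cdot,t)$ is the size distribution of a population of clusters, and $K(\xi,\eta)$ is the rate at which two clusters of sizes $\xi$ and $\eta$ merge. Each merger preserves mass. We only consider kernels which are homogeneous of degree $\lambda<1$, so that gelation plays no role. The two basic examples describe spherical particles in thermal motion in a gas. Particles which are large compared with the mean free path coagulate according to the Brownian kernel
\begin{equation}\label{eq:Brown}
K(\xi,\eta)=(\xi^{1/3}+\eta^{1/3})(\xi^{-1/3}+\eta^{-1/3}),
\end{equation}
and small particles according to the free-molecular, or ballistic, kernel
\begin{equation}\label{eq:FM}
K(\xi,\eta)=(\xi^{1/3}+\eta^{1/3})^2\bigl(\xi^{-1}+\eta^{-1}\bigr)^{1/2}.
\end{equation}

The \emph{scaling hypothesis} predicts that solutions with finite mass forget their initial data, in the sense that
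\begin{equation}\label{eq:scaling}
s(t)^2\phi(s(t)x,t)\longrightarrow u(x)\qquad\text{as }t\to\infty,
\end{equation}
where $s(t)$ is proportional to $t^{1/(1-\lambda)}$ and $u$ depends only on the kernel and the mass. For \eqref{eq:Brown} and \eqref{eq:FM}, the profile $u$ is called the self-preserving size distribution. It was computed numerically in \cite{FrW66,LFPH72}. The prediction presupposes that there is only one such profile. We refer to \cite{Ald99} for a survey of these questions.

For the solvable kernels the Laplace transform gives a complete answer \cite{MeP04}. For $K\equiv2$, for example, there is up to scaling one profile for each $\rho\in(0,1]$. It has finite mass if $\rho=1$ and a fat tail of order $x^{-1-\rho}$ if $\rho<1$.

For large classes of other kernels, profiles are known to exist, with finite mass \cite{EMR05,FoL05} and with fat tails \cite{NiV13,NTV16a}. The constructions use compactness and say nothing about uniqueness. Uniqueness with finite mass has been shown for the diagonal kernel \cite{LNV18} and for $K=2(\xi\eta)^{-\mu}$ with $\mu>0$ \cite{Lau18}, by arguments specific to these kernels. For $K=\xi^\alpha\eta^\beta+\xi^\beta\eta^\alpha$ with $\alpha\le0$, there are conditional results \cite{CaM11}, in which further moments of the two profiles are assumed to agree.

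A second group of results is perturbative. The programme started in \cite{NiV14} and completed in \cite{NTV15,NTV16} treats $K=2+\eps W$ with $W$ analytic and $\eps$ small; see \cite{Thr17} for fat tails. Throm \cite{Thr19} removed the analyticity and allowed $W$ to grow like $(\xi/\eta)^\mu+(\eta/\xi)^\mu$ with $\mu<1$. For bounded $W$, Ca\~nizo and Throm \cite{CaT21} also proved \eqref{eq:scaling}. None of these works applies to \eqref{eq:Brown} or \eqref{eq:FM}.

In this article we give a criterion for uniqueness which is neither perturbative nor tied to a particular formula for the kernel. Its main requirement is that $\xi^{-a}K(\xi,\eta)$ is a convex function of $\xi^{b-a}$ for suitable exponents $a\le0\le b$. Our first main result, Theorem~\ref{Thm:unique}, says that such a kernel has exactly one profile, up to scaling, for each tail exponent $\rho$ in the natural range, including $\rho=1$. Corollary~\ref{Cor:examples} lists the kernels to which we apply it, among them \eqref{eq:FM}. Our second main result, Theorem~\ref{Thm:stable}, bounds the profiles of an arbitrary kernel in terms of the profile of a comparable kernel from our class.

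Section~\ref{Sec:results} states the assumptions and the results. Section~\ref{Sec:previous} recalls known facts and rewrites the equation for the profiles. The comparison principle is proved in Section~\ref{Sec:prep}, and the two theorems are deduced from it in Sections~\ref{Sec:unique} and~\ref{Sec:stable}. One borderline case needs information on the profiles close to zero, which is obtained in Section~\ref{Sec:zero}. Appendix~\ref{Sec:examples} verifies the assumptions for the examples, and Appendix~\ref{Sec:existence} supplies the existence of a profile with finite mass in the generality needed here.

\section{Notation, assumptions and main results}\label{Sec:results}

\subsection{Moments, primitives and generalised convexity}

We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $r_+=\max\{r,0\}$. Integrals without limits extend over $(0,\infty)$. For a function $w$ on $(0,\infty)$ we put
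\[
M_s[w]:=\int x^sw(x)\dd x,\qquad N[w](z):=\int_z^\infty w(x)\dd x .
\]

Let $a<b$. We call a function $\Lambda$ \emph{$(a,b)$-convex} on an interval if $x^{-a}\Lambda(x)$ is a convex function of $t=x^{b-a}$ there. With
\[
\D:=(x\partial_x-a)(x\partial_x-b)=x^2\partial_x^2+(1-a-b)x\partial_x+ab
\]
we have $(b-a)^2t^2\partial_t^2(x^{-a}\Lambda)=x^{-a}\D\Lambda$. Hence a $C^2$ function is $(a,b)$-convex if and only if $\D\Lambda\ge0$.

If $M_b[|w|]<\infty$, we define the weighted second primitive
\begin{equation}\label{eq:P}
P[w](z):=\int x^a\bigl(x^{b-a}-z^{b-a}\bigr)_+w(x)\dd x,\qquad z>0 .
\end{equation}
It is continuously differentiable, with
\begin{equation}\label{eq:Pprime}
\partial_zP[w](z)=-(b-a)z^{b-a-1}\int_z^\infty x^aw(x)\dd x .
\end{equation}
In particular, $P[w]$ determines $w$. If $w\ge0$, then $P[w]$ is non-increasing and
\begin{equation}\label{eq:Plimits}
\lim_{z\to0}P[w](z)=M_b[w],\qquad 0\le P[w](z)\le\int_z^\infty x^bw(x)\dd x .
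\end{equation}

\subsection{Assumptions on the kernel}

Throughout, $\alpha\le0$, $\alpha\le\beta<1$ and $\lambda:=\alpha+\beta$. All kernels are measurable and symmetric and satisfy
\begin{equation}\label{eq:bounds}
x^\alpha y^\beta\lesssim K(x,y)\lesssim x^\alpha y^\beta\qquad\text{for }0<x\le y .
\end{equation}

\begin{definition}\label{Def:adm}
Such a kernel is \emph{admissible} if it belongs to $C^2((0,\infty)^2)$, is homogeneous of degree $\lambda$, and there are exponents $a<b$ with
\begin{equation}\label{eq:ab}
a\le0\le b,\qquad \lambda\le b<1+\alpha,
\end{equation}
such that, for all $x,y>0$,
\begin{align}
(x\partial_x-a)(x\partial_x-b)K(x,y)&\ge0,\label{eq:C1}\\
2x\partial_xK(x,y)+(1-a-b)K(x,y)&\ge0.\label{eq:C2}
\end{align}
In the borderline case $b=\lambda$ we require in addition that $\alpha=a=0$ and $\partial_xK\ge0$. We set $\rho_0:=\max\{\beta,b\}$, so that $0\le\rho_0<1$.
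\end{definition}

The borderline case is included for kernels such as $(x+y)^\lambda$. For singular kernels, that is for $\alpha<0$, we always have $b>\lambda$.

\subsection{Notion of self-similar profiles}

Let $\max\{\beta,0\}<\rho\le1$. We insert
\[
\phi(\xi,t)=s(t)^{-1-\rho}u\bigl(\xi/s(t)\bigr),\qquad s(t)=\bigl((\rho-\lambda)t\bigr)^{1/(\rho-\lambda)},
\]
into \eqref{eq:Smol} and integrate the resulting mass balance over $(0,x)$. This gives
\begin{equation}\label{eq:profile}
x^2u(x)=(1-\rho)\int_0^xyu(y)\dd y+\int_0^x\int_{x-y}^\infty yK(y,\eta)u(y)u(\eta)\dd\eta\dd y .
\end{equation}

\begin{definition}\label{Def:profile}
A \emph{$\rho$-profile} is a non-negative function $u\in L^1_{\mathrm{loc}}(0,\infty)$, $u\neq0$, which satisfies \eqref{eq:profile} almost everywhere and for which $\int\min\{x,x^s\}u(x)\dd x<\infty$ for every $s\in(0,\rho)$.
\end{definition}

For $\rho=1$ this includes every non-zero solution with finite mass, which is the notion used in \cite{Thr19}. No particular asymptotic form is prescribed at zero or at infinity. If $K$ is homogeneous and $u$ is a $\rho$-profile, then so is
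\[
u_\tau(x):=\tau^{1+\lambda}u(\tau x)
\]
for every $\tau>0$. Under this rescaling,
\begin{equation}\label{eq:rescale}
M_s[u_\tau]=\tau^{\lambda-s}M_s[u],\qquad P[u_\tau](z)=\tau^{\lambda-b}P[u](\tau z).
\end{equation}

\subsection{Main results}

\begin{theorem}\label{Thm:unique}
Let $K$ be admissible and $\rho\in(\rho_0,1]$. Then there is a $\rho$-profile $u$, and every $\rho$-profile is equal to $u_\tau$ for some $\tau>0$. For $\rho=1$ there is exactly one profile with $M_1[u]=1$. For $\rho<1$ there is exactly one profile with $\int_0^Rxu(x)\dd x\sim R^{1-\rho}$ as $R\to\infty$.
\end{theorem}

\begin{corollary}\label{Cor:examples}
The conclusion of Theorem~\ref{Thm:unique} holds for every $\rho\in(\max\{\beta,0\},1]$ for each of the following kernels:
\begin{enumerate}
\item[(i)] the free-molecular kernel \eqref{eq:FM};
\item[(ii)] $2+\eps\bigl((x/y)^\mu+(y/x)^\mu\bigr)$ with $0<\mu<1$ and any $\eps>0$, which includes \eqref{eq:Brown};
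\item[(iii)] $(x^\theta+y^\theta)(x^{-\mu}+y^{-\mu})$ with $\theta,\mu>0$ and $\theta+\mu<1$;
\item[(iv)] $(x^\theta+y^\theta)^{\lambda/\theta}$ with $0<\lambda<1$ and $\theta\ge\lambda$, which includes $(x+y)^\lambda$;
\item[(v)] $x^\alpha y^\beta+x^\beta y^\alpha$ with $-1<\alpha\le0\le\beta<1$, or with $\alpha\le\beta<0$ and $\beta<1+2\alpha$.
\end{enumerate}
\end{corollary}

The range of $\rho$ in the corollary contains the whole range of the existence theory \cite{NiV13,NTV16a}.

The second theorem concerns perturbations of the kernel, which need be neither small nor continuous.

\begin{theorem}\label{Thm:stable}
Let $K$ be admissible with $b>\lambda$, and let $\rho\in(\rho_0,1]$. Let $\widetilde K$ be measurable and symmetric, with $c_1K\le\widetilde K\le c_2K$ for constants $0<c_1\le c_2$. Let $\tilde u$ be any $\rho$-profile for $\widetilde K$, and let $u$ be the $\rho$-profile for $K$ with $M_b[u]=M_b[\tilde u]$. Then
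\begin{equation}\label{eq:sandwich}
P[u]\bigl(c_1^{-1/(b-\lambda)}z\bigr)\le P[\tilde u](z)\le P[u]\bigl(c_2^{-1/(b-\lambda)}z\bigr)\qquad\text{for all }z>0 .
\end{equation}
In particular, $c_1^{(s-b)/(b-\lambda)}M_s[u]\le M_s[\tilde u]\le c_2^{(s-b)/(b-\lambda)}M_s[u]$ for every $s>b$.
\end{theorem}

The bounds are attained for $\widetilde K=c_1K$ and $\widetilde K=c_2K$.

\subsection{Comparison with earlier uniqueness statements}

Corollary~\ref{Cor:examples}(ii) removes the smallness of $\eps$ from \cite{NTV15,NTV16,Thr17,Thr19} for the model perturbation $W=(x/y)^\mu+(y/x)^\mu$. Theorem~\ref{Thm:unique} does not contain the uniqueness theorem of \cite{Thr19}, however, since $W$ is only assumed to be continuous there. Theorem~\ref{Thm:stable} is a counterpart of the stability theorem of \cite{Thr19}. It is explicit and holds around non-solvable kernels, but it uses a weaker topology and needs $\widetilde K/K$ to be bounded. Part (v) of the corollary makes the results of \cite{CaM11} unconditional in the stated range. For $\rho=1$ and $\alpha=\beta\in(-1,0)$ it recovers part of \cite{Lau18}.

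Our proof does not linearise around an explicit solution. We test the equation with $\min\{x,z\}$, which gives a relation $\F[u](z)=0$ for every $z>0$. The key observation is that $\F$ acts on $P[u]$ like an elliptic operator: if $P[u]\ge P[v]$ everywhere, with equality at $z$, then $\F[u](z)\ge\F[v](z)$. Moreover, the rescalings of a profile are ordered by \eqref{eq:rescale}, because $b\ge\lambda$. We can therefore use the sliding method of Berestycki and Nirenberg \cite{BeN91}.

Two further ingredients are borrowed. Orders defined by generalised convex functions are classical \cite{KaS66}. Weighted first primitives were used to prove uniqueness for coagulation equations in \cite{FoL06a,Lau18}, and \cite{Lau18} also normalises the profiles by a moment other than the mass.

We point out two limitations. First, we do not prove the convergence \eqref{eq:scaling}. The functions which define $P$ are different from those with which the equation is tested, so our argument gives no comparison principle for \eqref{eq:Smol}. Second, kernels with $\alpha>0$ are not covered, and neither are the kernels in (iv) with $\theta<\lambda$.

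\section{Previous results and first consequences}\label{Sec:previous}

We first recall the existence of fat-tailed profiles, which is proved in \cite{NiV13} for $\alpha=0$ and in \cite{NTV16a} for $\alpha<0$. It is used only for the existence part of Theorem~\ref{Thm:unique}.

\begin{proposition}\label{Prop:fat}
Let $K\in C^1((0,\infty)^2)$ be symmetric and homogeneous, and assume \eqref{eq:bounds} and $|x\partial_xK|\lesssim K$. For every $\rho\in(\max\{\beta,0\},1)$, equation \eqref{eq:profile} has a non-negative solution with $\int_0^Rxu(x)\dd x\sim R^{1-\rho}$ as $R\to\infty$.
\end{proposition}

A measure which solves \eqref{eq:profile} has a density, since the right-hand side is a function. These solutions are therefore $\rho$-profiles. The proposition applies to admissible kernels. Indeed, \eqref{eq:C2} bounds $x\partial_xK/K$ from below, and an upper bound follows from symmetry and $x\partial_xK+y\partial_yK=\lambda K$.

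The remaining statements of this section use only symmetry and \eqref{eq:bounds}. The next one is due to Niethammer and Vel\'azquez \cite[Lemma~2.1]{NiV11}. We repeat their argument because our kernels are different.

\begin{lemma}\label{Lem:moments}
Every $\rho$-profile satisfies $\int_z^{3z}u\dd x\lesssim z^{-\lambda}$ for $z>0$, with a constant which depends only on $K$. Consequently $\int_0^zx^su\dd x\lesssim z^{s-\lambda}$ for each $s>\lambda$, and $M_s[u]<\infty$ for $s\in(\lambda,\rho)$.
\end{lemma}

\begin{proof}
We integrate \eqref{eq:profile} over $(z,4z)$. If $y\in(z,3z)$ and $\eta\in(z,4z)$, the set of $x\in(z,4z)$ with $y<x<y+\eta$ has length at least $z$. Hence
\[
16z^2\int_z^{4z}u\dd x\gtrsim z^{2+\lambda}\int_z^{3z}u\dd y\int_z^{4z}u\dd\eta .
\]
This gives the first claim. The others follow by dyadic summation and Definition~\ref{Def:profile}.
\end{proof}

To integrate \eqref{eq:profile} once more, we introduce
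\begin{align*}
m_z(x,y)&:=\min\{x,z\}+\min\{y,z\}-\min\{x+y,z\},\\
\ell_z(x)&:=(1-\rho)x\,\one_{\{x\le z\}}-\rho z\,\one_{\{x>z\}},
\end{align*}
and
\begin{equation}\label{eq:F}
\F[u](z):=\frac12\iint K(x,y)m_z(x,y)u(x)u(y)\dd x\dd y+\int\ell_z(x)u(x)\dd x .
\end{equation}
Explicitly,
\begin{equation}\label{eq:m}
m_z(x,y)=\begin{cases}\bigl(x-(z-y)_+\bigr)_+&\text{if }x\le z,\\ \min\{y,z\}&\text{if }x\ge z.\end{cases}
\end{equation}

\begin{lemma}\label{Lem:F}
Every $\rho$-profile satisfies $\F[u](z)=0$ for all $z>0$.
\end{lemma}

\begin{proof}
We multiply \eqref{eq:profile} by $z/x^2$, integrate over $x>z$ and use Tonelli's theorem. We have
\begin{align*}
zy\int_z^\infty\one_{\{y<x\}}\frac{\dd x}{x^2}&=\min\{y,z\},\\
zy\int_z^\infty\one_{\{y<x<y+\eta\}}\frac{\dd x}{x^2}&=\min\{y,z\}-\frac{y}{y+\eta}\min\{y+\eta,z\}.
\end{align*}
The symmetric part of the last expression in $(y,\eta)$ is $\frac12m_z(y,\eta)$. Therefore
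\[
zN[u](z)=(1-\rho)\int\min\{y,z\}u(y)\dd y+\frac12\iint K(y,\eta)m_z(y,\eta)u(y)u(\eta)\dd y\dd\eta ,
\]
which is the claim.
\end{proof}

\begin{lemma}\label{Lem:Km}
Let $\gamma\in[\alpha,1+\alpha]$ and $\gamma'\ge\beta$. Then, for all $x,y,z>0$,
\[
0\le K(x,y)m_z(x,y)\lesssim z^{1+\lambda-\gamma-\gamma'}\bigl(x^\gamma y^{\gamma'}+x^{\gamma'}y^\gamma\bigr).
\]
\end{lemma}

\begin{proof}
By symmetry we may assume $x\le y$. Then $0\le m_z(x,y)\le\min\{x,z\}\one_{\{y>z/2\}}$. It remains to combine \eqref{eq:bounds} with $x^\alpha\min\{x,z\}\le z^{1+\alpha-\gamma}x^\gamma$ and $y^\beta\one_{\{y>z/2\}}\le(z/2)^{\beta-\gamma'}y^{\gamma'}$.
\end{proof}

\section{Preparing the proof of uniqueness}\label{Sec:prep}

\subsection{Notation}

From now on $K$ is admissible and $\rho\in(\rho_0,1]$. We fix $\kappa\in(\rho_0,\rho)$, and then $\gamma$ and $\gamma'$ such that
\begin{equation}\label{eq:gammas}
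b<\gamma<\min\{\kappa,1+\alpha\},\qquad \max\{\gamma,\beta\}<\gamma'<\kappa,\qquad \gamma+\gamma'-\lambda>\kappa .
\end{equation}
The last condition holds for $\gamma'$ close to $\kappa$, because $\gamma>b\ge\lambda$.

Let $Y$ be the set of non-negative measurable functions $u\ne0$ with
\[
\|u\|:=M_b[u]+M_\kappa[u]<\infty .
\]
The moments of order $\gamma$ and $\gamma'$ are bounded by $\|u\|$, and $|\ell_z(x)|\le z^{1-b}x^b$. By Lemma~\ref{Lem:Km}, $\F[u]$ is therefore well defined for $u\in Y$. We call $u\in Y$ a \emph{supersolution} if $\F[u]\le0$ on $(0,\infty)$, and a \emph{subsolution} if $\F[u]\ge0$ on $(0,\infty)$. Both properties are preserved by rescaling, since $\F[u_\tau](z)=\tau^{\lambda-1}\F[u](\tau z)$.

\begin{remark}\label{Rem:support}
A supersolution $u$ has unbounded support, and hence $P[u]>0$ on $(0,\infty)$. Indeed, suppose that the supremum $L$ of the support were finite. At $z=3L/2$, the first term in \eqref{eq:F} would then be positive and the second non-negative.
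\end{remark}

For $h\in Y$ we define the linear operator
\[
\LL_h[w](z):=\iint K(x,y)m_z(x,y)w(x)h(y)\dd x\dd y+\int\ell_z(x)w(x)\dd x .
\]
The integrals converge absolutely if $M_b[|w|]+M_{\gamma'}[|w|]<\infty$. By the symmetry of $Km_z$,
\begin{equation}\label{eq:difference}
\F[u]-\F[v]=\LL_h[u-v]\qquad\text{for }u,v\in Y\text{ and }h=\tfrac12(u+v).
\end{equation}

\subsection{The sign of $\LL_h$ at a contact point}

The next lemma says that, at a zero minimum of $P[w]$, a test function may have a jump and a corner of either sign.

\begin{lemma}\label{Lem:contact}
Let $z>0$, and let $\Lambda$ be $(a,b)$-convex on $(0,z)$ and on $(z,\infty)$. Assume that $\Lambda$ and $\Lambda'$ have finite one-sided limits at $z$, and that $\Lambda(x)=o(x^b)$ as $x\to0$. Let $x^bw$ and $\Lambda w$ be integrable, and assume that $P[w]\ge0$ on $(0,\infty)$ and $P[w](z)=0$. Then
\[
\int\Lambda(x)w(x)\dd x\ge0 .
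\]
The inequality is strict if $\Lambda$ and $P[w]$ are both positive on some interval $(0,\delta)$.
\end{lemma}

\begin{proof}
Write $\Lambda(x)=x^ag(x^{b-a})$ and $t_0=z^{b-a}$. Then $g$ is convex on $(0,t_0)$ and on $(t_0,\infty)$. Since $g(t)=o(t)$ as $t\to0$, we have $g(0+)=g'(0+)=0$. Let $\nu$ be the restriction of the distribution $g''$ to $(0,\infty)\setminus\{t_0\}$. This is a non-negative measure which is finite on bounded sets. Put
\[
G(t):=\int(t-r)_+\,\nu(\mathrm{d}r).
\]
The function $g-G$ vanishes on $(0,t_0)$ and is affine on $(t_0,\infty)$. Thus there are $d_0,d_1\in\R$ such that, for $x\neq z$,
\[
\Lambda(x)=x^aG(x^{b-a})+d_0\,x^a\one_{\{x>z\}}+d_1\,x^a\bigl(x^{b-a}-z^{b-a}\bigr)_+ .
\]
The last two terms are bounded by a multiple of $x^b$. Hence the first term, which is non-negative, is integrable against $|w|$, and Fubini's theorem gives
\[
\int\Lambda w\dd x=\int P[w]\bigl(r^{1/(b-a)}\bigr)\,\nu(\mathrm{d}r)+d_0\int_z^\infty x^aw\dd x+d_1P[w](z).
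\]
The third term vanishes by assumption. The second vanishes by \eqref{eq:Pprime}, because $P[w]$ has a minimum at $z$. The first is non-negative.

If $\Lambda>0$ on $(0,\delta)$, where we may take $\delta<z$, then $\nu\bigl((0,\delta^{b-a})\bigr)>0$. This gives the last claim.
\end{proof}

The following proposition is the core of the proof. It explains the conditions \eqref{eq:ab}--\eqref{eq:C2}.

\begin{proposition}\label{Prop:contact}
Let $h\in Y$ and $M_b[|w|]+M_{\gamma'}[|w|]<\infty$. If $P[w]\ge0$ on $(0,\infty)$ and $P[w](z)=0$ for some $z>0$, then
\[
\LL_h[w](z)\ge0 .
\]
The inequality is strict if $h$ has unbounded support and $P[w]>0$ on some interval $(0,\delta)$.
\end{proposition}

\begin{proof}
We first apply Lemma~\ref{Lem:contact} to $\ell_z$. Since $a\le0\le b<1$, we have $\ell_z(x)=o(x^b)$ as $x\to0$, and
\[
\D\ell_z(x)=\begin{cases}(1-\rho)(1-a)(1-b)x&\text{if }x<z,\\ -ab\rho z&\text{if }x>z\end{cases}
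\]
is non-negative. Hence $\int\ell_zw\dd x\ge0$.

Next we fix $y>0$ and consider $\Lambda(x):=K(x,y)m_z(x,y)$. By \eqref{eq:m}, $\Lambda$ is a positive multiple of $K(\cdot,y)$ on $(z,\infty)$. It is $(a,b)$-convex there by \eqref{eq:C1}. On $(0,z)$ we have $\Lambda(x)=(x-c)_+K(x,y)$ with $c=(z-y)_+$. For $c<x<z$, the product rule together with \eqref{eq:C1} and \eqref{eq:C2} gives
\[
\D\Lambda=(x-c)\,\D K+x\bigl(2x\partial_xK+(1-a-b)K\bigr)\ge0 .
\]
Moreover, $\Lambda$ is continuous and non-negative, and it vanishes for $x\le c$. It is therefore $(a,b)$-convex on all of $(0,z)$. As $x\to0$ we have $\Lambda(x)=O(x^{1+\alpha})=o(x^b)$, and $\Lambda w$ is integrable by Lemma~\ref{Lem:Km}. Lemma~\ref{Lem:contact} now yields
\begin{equation}\label{eq:eachy}
\int K(x,y)m_z(x,y)w(x)\dd x\ge0\qquad\text{for every }y>0 .
\end{equation}
Integrating against $h(y)$ proves the first claim.

If $y\ge z$, then $c=0$ and $\Lambda>0$. So \eqref{eq:eachy} is strict for these $y$ when $P[w]>0$ close to zero. This proves the second claim.
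\end{proof}

\subsection{A maximum principle for large sizes}

For large $z$ the linear part of $\F$ dominates. This allows us to avoid any analysis of the tails of the profiles.

\begin{lemma}\label{Lem:far}
For every $A>0$ there is $R\ge1$ with the following property. Let $u$ be a supersolution and $v$ a subsolution with $\|u\|,\|v\|\le A$. If $P[v]\le P[u]$ on $(0,R]$, then $P[v]\le P[u]$ on $(0,\infty)$.
\end{lemma}

\begin{proof}
We use the barrier $\zeta(x):=x^{-1-\kappa}\one_{\{x>1\}}$. Its moments of order less than $\kappa$ are finite, and $P[\zeta]>0$. For $z\ge1$, the function $P[\zeta](z)$ is a constant multiple of $z^{b-\kappa}$, and
\[
\int\ell_z\zeta\dd x=(1-\rho)\frac{z^{1-\kappa}-1}{1-\kappa}-\frac{\rho}{\kappa}z^{1-\kappa}\le-\frac{\rho-\kappa}{\kappa(1-\kappa)}z^{1-\kappa}.
\]
Let $h=\frac12(u+v)$. By Lemma~\ref{Lem:Km},
\[
\LL_h[\zeta](z)\le CAz^{1+\lambda-\gamma-\gamma'}-\frac{\rho-\kappa}{\kappa(1-\kappa)}z^{1-\kappa}\qquad\text{for }z\ge1 .
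\]
By \eqref{eq:gammas} we can choose $R\ge1$, independently of $u$ and $v$, such that the right-hand side is negative for $z\ge R$.

Now assume that $P[v]\le P[u]$ holds on $(0,R]$ but not everywhere. The quotient $P[v-u]/P[\zeta]$ is continuous, and it is non-positive on $(0,R]$. It tends to zero at infinity by \eqref{eq:Plimits}, since $M_\kappa[u+v]<\infty$. It therefore attains a maximum $\vartheta>0$ at some point $z>R$. The function $w:=\vartheta\zeta+u-v$ satisfies $P[w]\ge0$ and $P[w](z)=0$. Proposition~\ref{Prop:contact} and \eqref{eq:difference} give
\[
0\le\LL_h[w](z)=\vartheta\LL_h[\zeta](z)+\F[u](z)-\F[v](z)<0 ,
\]
which is a contradiction.
\end{proof}

\subsection{The comparison principle}

\begin{proposition}\label{Prop:comparison}
Let $u$ be a supersolution and $v$ a subsolution.
\begin{enumerate}
\item[(i)] If $P[v]<P[u]$ on some interval $(0,\delta]$, then $P[v]<P[u]$ on $(0,\infty)$.
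\item[(ii)] If $b>\lambda$ and $M_b[v]\le M_b[u]$, then $P[v]\le P[u]$ on $(0,\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Since $\lambda\le b<\kappa$, it follows from \eqref{eq:rescale} that
\[
\|v_\tau\|\le\|v\|\quad\text{and}\quad P[v_\tau](z)\le P[v](\tau z)\le P[v](z)\qquad\text{for }\tau\ge1 .
\]
Let $R$ be given by Lemma~\ref{Lem:far} for $A=\max\{\|u\|,\|v\|\}$. We may assume $\delta<R$. Consider the closed set
\[
T:=\bigl\{\tau\ge1\;:\;P[v_\tau]\le P[u]\text{ on }[\delta,R]\bigr\}.
\]
It contains all large $\tau$, because $P[v](\tau\delta)\to0$ as $\tau\to\infty$, while $P[u](R)>0$ by Remark~\ref{Rem:support}. Let $\tau_*:=\min T$ and $w:=u-v_{\tau_*}$.

We have $P[w]>0$ on $(0,\delta]$ and $P[w]\ge0$ on $[\delta,R]$. By Lemma~\ref{Lem:far}, $P[w]\ge0$ everywhere. Suppose that $P[w](z)=0$ for some $z>0$. The function $h=\frac12(u+v_{\tau_*})$ has unbounded support, so the strict form of Proposition~\ref{Prop:contact} gives
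\[
0<\LL_h[w](z)=\F[u](z)-\F[v_{\tau_*}](z)\le0 ,
\]
which is impossible. Thus $P[w]>0$ on $(0,\infty)$.

Since $[\delta,R]$ is compact and $P[v_\tau](z)$ is continuous in $(\tau,z)$, the set $T$ contains every $\tau\ge1$ sufficiently close to $\tau_*$. Hence $\tau_*=1$, which proves (i).

(ii) For $\tau>1$ we have $M_b[v_\tau]<M_b[u]$. By \eqref{eq:Plimits}, part (i) applies to $u$ and $v_\tau$. It remains to let $\tau\to1$.
\end{proof}

\subsection{Behaviour close to zero in the borderline case}

If $b=\lambda$, rescaling does not change $M_b$, and we need the next term of $P[u]$ at zero.

\begin{proposition}\label{Prop:zero}
Let $b=\lambda$. Then every $\rho$-profile satisfies $M_\lambda[u]<\infty$. If $u$ and $v$ are $\rho$-profiles with $M_\lambda[u]=M_\lambda[v]$, there are $c,q>0$ such that
\[
\lim_{z\to0}\frac{N[v_\tau](z)}{N[u](z)}=c\,\tau^q\qquad\text{for every }\tau>0 .
\]
\end{proposition}

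The proof is independent of the comparison principle, and we postpone it to Section~\ref{Sec:zero}.

\section{Uniqueness of profiles -- Proof of Theorem~\ref{Thm:unique}}\label{Sec:unique}

Let $u$ and $v$ be $\rho$-profiles. They belong to $Y$ by Lemma~\ref{Lem:moments} and, if $b=\lambda$, by Proposition~\ref{Prop:zero}. By Lemma~\ref{Lem:F}, each of them is both a subsolution and a supersolution.

\emph{The case $b>\lambda$.} After rescaling $v$ we have $M_b[v]=M_b[u]$. Proposition~\ref{Prop:comparison}(ii), applied in both directions, gives $P[u]=P[v]$. Hence $u=v$.

\emph{The case $b=\lambda$.} Here $a=0$. Suppose first that $M_\lambda[v]<M_\lambda[u]$. The same inequality then holds for every $v_\tau$, $\tau>0$. By \eqref{eq:Plimits} and Proposition~\ref{Prop:comparison}(i),
\[
P[v](\tau z)=P[v_\tau](z)<P[u](z)\qquad\text{for all }\tau,z>0 .
\]
Letting $\tau\to0$ and then $z\to\infty$ gives $M_\lambda[v]=0$, which is false. By symmetry we conclude that $M_\lambda[u]=M_\lambda[v]$.

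We can now rescale $v$ so that $c=1$ in Proposition~\ref{Prop:zero}. Let $\tau>1$. Then $N[v_\tau]>N[u]$ close to zero. By Fubini's theorem,
\[
P[u](z)=M_\lambda[u]-\lambda\int_0^zx^{\lambda-1}N[u](x)\dd x ,
\]
and the same formula holds for $v_\tau$. Hence $P[v_\tau]<P[u]$ close to zero, and then everywhere by Proposition~\ref{Prop:comparison}(i). Letting $\tau\to1$ gives $P[v]\le P[u]$. Exchanging $u$ and $v$, we obtain $u=v$.

Thus all $\rho$-profiles are rescalings of one another. For $\rho<1$, a profile with the stated normalisation exists by Proposition~\ref{Prop:fat}. Rescaling multiplies $\lim_{R\to\infty}R^{\rho-1}\int_0^Rxu\dd x$ by $\tau^{\lambda-\rho}$, so there is only one. For $\rho=1$, a profile with finite mass exists by Proposition~\ref{Prop:finite} below. Rescaling multiplies its mass by $\tau^{\lambda-1}$, so exactly one profile has mass one.\qed

\section{Stability of profiles -- Proof of Theorem~\ref{Thm:stable}}\label{Sec:stable}

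Lemmas~\ref{Lem:moments} and~\ref{Lem:F} apply to the kernel $\widetilde K$. Hence $\tilde u\in Y$ and, for $j=1,2$,
\[
\F[c_j\tilde u](z)=\frac{c_j}{2}\iint\bigl(c_jK-\widetilde K\bigr)(x,y)\,m_z(x,y)\tilde u(x)\tilde u(y)\dd x\dd y ,
\]
where $\F$ is the operator \eqref{eq:F} for the kernel $K$. So $c_1\tilde u$ is a supersolution and $c_2\tilde u$ is a subsolution.

Let $\tau_j:=c_j^{-1/(b-\lambda)}$. By \eqref{eq:rescale}, $M_b[u_{\tau_j}]=M_b[c_j\tilde u]$ and $P[u_{\tau_j}](z)=c_jP[u](\tau_jz)$. Proposition~\ref{Prop:comparison}(ii) gives
\[
P[u_{\tau_1}]\le c_1P[\tilde u]\qquad\text{and}\qquad c_2P[\tilde u]\le P[u_{\tau_2}],
\]
which is \eqref{eq:sandwich}. The bounds on the moments follow from the identity
\[
\int z^{s-b-1}P[w](z)\dd z=\frac{b-a}{(s-a)(s-b)}M_s[w],
\]
valid for $w\ge0$ and $s>b$.\qed

\section{Proof of Proposition~\ref{Prop:zero}}\label{Sec:zero}

In this section $\alpha=a=0$ and $b=\beta=\lambda\in(0,1)$. For the kernel $x^\lambda+y^\lambda$ and $\rho=1$, Fournier and Lauren\c{c}ot \cite{FoL06b} showed that $M_\lambda[u]$ determines the exponent of $u$ at zero. We need an integrated version of this fact for our kernels.

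\subsection{The form of the kernel}

The function $k(t):=K(t^{1/\lambda},1)$ is convex and non-decreasing, and $k(t)=t\,k(1/t)$. Multiplying $K$ by a constant divides all profiles by that constant, so we may assume $k(0+)=1$. Then $k(t)\ge\max\{1,t\}$. Also $k(t)/t\to1$ as $t\to\infty$, so $k'\le1$ by convexity. Thus $1+t-k(t)$ is non-negative and concave. It follows that
\[
S(x,y):=x^\lambda+y^\lambda-K(x,y)\quad\text{satisfies}\quad 0\le S(x,y)\le\min\{x,y\}^\lambda ,
\]
and that $S$ is either positive everywhere or identically zero.

\subsection{The equation for the Laplace transform}

Let $u$ be a $\rho$-profile. For $p>0$ we define
\begin{gather*}
\Phi_s(p):=\int x^s(1-\ee^{-px})u(x)\dd x,\qquad \Phi:=\Phi_0,\\
B(p):=\frac12\iint S(x,y)(1-\ee^{-px})(1-\ee^{-py})u(x)u(y)\dd x\dd y .
\end{gather*}
The function $B$ is non-decreasing, and the bound on $S$ gives
\begin{equation}\label{eq:B}
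0\le B\le\tfrac12\Phi_{\lambda/2}^2\le\tfrac12\Phi\Phi_\lambda<\infty .
\end{equation}
We multiply $\F[u](z)=0$ by $p^2\ee^{-pz}$ and integrate. Since $\int p^2\ee^{-pz}\min\{x,z\}\dd z=1-\ee^{-px}$, we obtain
\[
\rho\Phi-p\Phi'=\Phi\Phi_\lambda-B .
\]
By \eqref{eq:B} this implies $\Phi_\lambda\le2\rho$. Letting $p\to\infty$ shows $M_\lambda[u]<\infty$, which is the first claim. With
\[
\sigma:=\rho-M_\lambda[u],\qquad E(p):=\int x^\lambda\ee^{-px}u(x)\dd x ,
\]
the equation becomes
\begin{equation}\label{eq:ODE}
p\Phi'=(\sigma+E)\Phi+B .
\end{equation}
In particular $p^{-\sigma}\Phi$ is non-decreasing. On the other hand, $\Phi(p)=o(p^\lambda)$ as $p\to\infty$ by dominated convergence. Hence $\sigma<\lambda$.

\subsection{Asymptotics}

By the Cauchy--Schwarz inequality,
\[
\Phi_{\lambda/2}\le\Bigl(\Phi\int_0^\delta x^\lambda u\dd x\Bigr)^{1/2}+\int_\delta^\infty x^{\lambda/2}u\dd x\qquad\text{for every }\delta>0 .
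\]
If $\Phi$ is unbounded, this and \eqref{eq:B} give $B=o(\Phi)$. By \eqref{eq:ODE} we then have $p\Phi'/\Phi\to\sigma$ as $p\to\infty$, which forces $\sigma\ge0$. So $\Phi$ is bounded if $\sigma<0$, and $\Phi(p)=p^{\sigma+o(1)}$ if $\sigma\ge0$.

Let $\sigma\ge0$. Since $N[u](z)\lesssim\Phi(1/z)$, we have $M_s[u]<\infty$ for $s\in(\sigma,\lambda]$. If moreover $s\ge\lambda/2$, then
\begin{equation}\label{eq:errors}
E(p)\le p^{s-\lambda}M_s[u],\qquad B(p)\le p^{2s-\lambda}M_s[u]^2 .
\end{equation}

If $\sigma>0$, we choose $s$ with $\max\{\sigma,\lambda/2\}<s<(\lambda+\sigma)/2$. For $p\ge1$ we have $\Phi\gtrsim p^\sigma$, and hence
\[
0\le p\,\partial_p\log(p^{-\sigma}\Phi)=E+B/\Phi\lesssim p^{s-\lambda}+p^{2s-\lambda-\sigma}.
\]
Both exponents are negative, so $p^{-\sigma}\Phi$ has a finite positive limit.

If $\sigma=0$, we take $s=\lambda/2$ in \eqref{eq:errors}. Then $B$ has a finite limit $B_\infty$, and $p\Phi'=B+O(p^{-\lambda/4})$. If $S>0$, then $B_\infty>0$ and $\Phi\sim B_\infty\log p$. If $S\equiv0$, then $\Phi$ is bounded.

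In all cases $\Phi(p)\sim C\,\Theta(p)$ as $p\to\infty$ for some $C>0$, where
\[
\Theta(p):=\begin{cases}\log p&\text{if }\sigma=0\text{ and }S>0,\\ p^{\sigma_+}&\text{otherwise.}\end{cases}
\]
Now $\Phi(p)/p$ is the Laplace transform of the monotone function $N[u]$, and $\sigma_+<1$. Karamata's Tauberian theorem and the monotone density theorem \cite[Section~XIII.5]{Fel71} give
\[
N[u](z)\sim\frac{C}{\Gamma(1-\sigma_+)}\Theta(1/z)\qquad\text{as }z\to0 .
\]
The function $\Theta$ depends on $u$ only through $M_\lambda[u]$. Since $N[v_\tau](z)=\tau^\lambda N[v](\tau z)$, the proposition follows with $q=\lambda-\sigma_+>0$.\qed

\appendix

\section{Admissible kernels -- Proof of Corollary~\ref{Cor:examples}}\label{Sec:examples}

By homogeneity it suffices to check \eqref{eq:C1} and \eqref{eq:C2} at $y=1$. We use $\D x^s=(s-a)(s-b)x^s$. Except for the constant kernel, our choices satisfy $b\le\max\{\beta,0\}$, so that $\rho_0=\max\{\beta,0\}$.

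\medskip
(i) Here $\alpha=-\frac12$, $\beta=\frac23$ and $\lambda=\frac16$. We take $b=-a=\frac15$. Let $L(r):=\log K(\ee^r,1)$, $T_1:=\tanh(r/6)$ and $T_2:=\tanh(r/2)$. Since
\[
K(\ee^r,1)=4\sqrt2\,\ee^{r/12}\cosh^2(r/6)\cosh^{1/2}(r/2),
\]
we have
\[
L'=\frac1{12}+\frac{T_1}{3}+\frac{T_2}{4},\qquad L''=\frac{1-T_1^2}{18}+\frac{1-T_2^2}{8}>0 .
\]
Condition \eqref{eq:C2} reads $L'\ge-\frac12$, which holds. Condition \eqref{eq:C1} reads $L''+(L')^2\ge\frac1{25}$. This is clear if $|L'|\ge\frac15$. Otherwise we use that $T_1$ and $T_2$ have the same sign and that $|T_1|\le|T_2|$. We obtain $\frac7{12}|T_1|\le\frac15+\frac1{12}$, hence $|T_1|\le\frac{17}{35}<\frac12$, and therefore $L''\ge\frac1{24}$.

\medskip
(ii) Here $\beta=-\alpha=\mu$ and $\lambda=0$. We fix $a$ with $-\mu<a<\min\{0,1-2\mu\}$. For $0<b<\mu$,
\begin{align*}
\D K(x,1)&=2ab+\eps(\mu-a)(\mu-b)x^\mu+\eps(\mu+a)(\mu+b)x^{-\mu}\\
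&\ge2ab+2\eps\sqrt{(\mu^2-a^2)(\mu^2-b^2)}.
\end{align*}
This is positive for small $b$. Since $x\partial_xK\ge-\mu K$, conditions \eqref{eq:ab} and \eqref{eq:C2} also hold for small $b>0$.

\medskip
(iii) Here $\alpha=-\mu$, $\beta=\theta$ and $K(x,1)=x^{-\mu}+x^\theta+x^\lambda+1$. Condition \eqref{eq:C2} holds if $a+b\le1-2\mu$, and $\lambda<1-2\mu$ by assumption. If $\lambda<0$, we take $a=\lambda$ and $b=0$. Then \eqref{eq:C1} holds term by term. If $\lambda\ge0$, we take $a=0$ and $b$ slightly larger than $\lambda$. Then
\[
\D K(x,1)=\mu(\mu+b)x^{-\mu}+\theta(\theta-b)x^\theta-\lambda(b-\lambda)x^\lambda\ge0 ,
\]
because $x^\lambda\le x^{-\mu}+x^\theta$.

\medskip
(iv) This is the borderline case $\alpha=a=0$, $b=\lambda$. The kernel is increasing in $x$, which gives \eqref{eq:C2}. The function $K(t^{1/\lambda},1)$ is the $\ell^{\theta/\lambda}$-norm of $(t,1)$, so it is convex in $t$.

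\medskip
(v) We have $x\partial_xK\ge\alpha K$, so \eqref{eq:C2} holds if $a+b\le1+2\alpha$. Condition \eqref{eq:C1} holds if neither $\alpha$ nor $\beta$ lies in $(a,b)$. The following choices meet these requirements and \eqref{eq:ab}.
\begin{itemize}
\item If $\alpha<0<\beta$, take $a=\alpha$ and $\max\{\lambda,0\}<b<\min\{\beta,1+\alpha\}$.
\item If $\alpha<0=\beta$, take $a=\alpha$ and $b=0$.
\item If $\beta<0$, take $a=\beta$ and $b=0$. Here $\beta<1+2\alpha$ implies $\alpha>-1$.
\item If $\alpha=\beta=0$, take $a=0$ and $0<b<\rho$.
\end{itemize}
The remaining case $\alpha=0<\beta$ is contained in (iv).\qed

\begin{remark}
In (i), the function $L''+(L')^2-\frac1{25}$ is positive and has positive limits as $r\to\pm\infty$, and $L'$ is bounded. After lowering $a$ slightly, the left-hand sides of \eqref{eq:C1} and \eqref{eq:C2} are therefore both bounded below by a positive multiple of $K$. Hence $K(x,y)\exp\bigl(V(\log(x/y))\bigr)$ is admissible for every even and bounded $V\in C^2(\R)$ with $\|V'\|_\infty+\|V''\|_\infty$ sufficiently small. Theorem~\ref{Thm:unique} thus holds in a neighbourhood of the free-molecular kernel.
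\end{remark}

\section{Existence of a profile with finite mass}\label{Sec:existence}

For several of our examples the following statement is contained in \cite{EMR05,FoL05}. In general it follows from Proposition~\ref{Prop:fat} by letting $\rho\to1$.

\begin{proposition}\label{Prop:finite}
Every admissible kernel has a $1$-profile with finite mass.
\end{proposition}

\begin{proof}
Fix $\kappa\in(\rho_0,1)$, and $\gamma,\gamma'$ as in \eqref{eq:gammas}. Let $\kappa<\rho_1<\rho_2<\cdots$ converge to $1$. Let $u^n$ be a $\rho_n$-profile, rescaled so that $M_{\gamma'}[u^n]=1$. By Lemma~\ref{Lem:moments}, $M_\gamma[u^n]\lesssim1$.

We multiply $\F[u^n](z)=0$, with $\rho=\rho_n$, by $z^{\kappa-2}$ and integrate over $z>1$. The quadratic term is bounded uniformly in $n$, by Lemma~\ref{Lem:Km} and \eqref{eq:gammas}. For the linear term we compute
\[
\int_1^\infty z^{\kappa-2}\ell_z(x)\dd z=\begin{cases}\dfrac{1-\rho_n}{1-\kappa}\,x&\text{if }x\le1,\\[2ex] \dfrac{\rho_n}{\kappa}-\dfrac{\rho_n-\kappa}{\kappa(1-\kappa)}\,x^\kappa&\text{if }x>1.\end{cases}
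\]
Since $\min\{x,1\}\le x^{\gamma'}$, we conclude that $\int_1^\infty x^\kappa u^n\dd x\lesssim1$.

Together with Lemma~\ref{Lem:moments}, this shows that the measures $(x^\gamma+x^{\gamma'})u^n\dd x$ are bounded and tight on $(0,\infty)$. Along a subsequence they converge narrowly to $(x^\gamma+x^{\gamma'})\,U(\mathrm{d}x)$, where $U$ is a non-negative measure with $\int x^{\gamma'}U(\mathrm{d}x)=1$. Lemma~\ref{Lem:Km} allows us to pass to the limit in $\F[u^n](z)=0$. For every $z$ which is not an atom of $U$ we get
\begin{equation}\label{eq:limit}
U\bigl((z,\infty)\bigr)=\frac1{2z}\iint K(x,y)m_z(x,y)\,U(\mathrm{d}x)U(\mathrm{d}y).
\end{equation}
By the computation in the proof of Lemma~\ref{Lem:F}, the right-hand side equals $\int_z^\infty x^{-2}J(x)\dd x$, where
\[
J(x):=\iint\one_{\{y<x<y+\eta\}}\,yK(y,\eta)\,U(\mathrm{d}y)U(\mathrm{d}\eta).
\]
Hence $U$ has the density $u=x^{-2}J$, which solves \eqref{eq:profile} with $\rho=1$.

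Finally, suppose that $M_s[u]<\infty$ for some $s\ge\gamma'$. Then \eqref{eq:limit} and Lemma~\ref{Lem:Km} give $N[u](z)\lesssim z^{-s-(\gamma-\lambda)}$, so the moment of order $s+(\gamma-\lambda)/2$ is finite as well. By induction, all moments of order at least $\gamma'$ are finite. In particular $M_1[u]<\infty$, and $u$ is a $1$-profile.
\end{proof}

\end{document}
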